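\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\XX}{\mathscr{X}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\MM}{\mathscr{M}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}

\title{A Hilbert--Mumford criterion for degenerations of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every one-parameter family of polarized K3 surfaces has, after a finite base change, a limit which is Chow semi-stable for all large powers of the polarization. The limit is semi log canonical with trivial dualizing sheaf, and the polarization extends to it as an invertible sheaf. The bound on the power depends only on the degree, so the normalized GIT compactifications of the moduli space of polarized K3 surfaces stabilize. The main tool is a Hilbert--Mumford criterion which involves only semi log canonical degenerations.
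\end{abstract}

\maketitle

\section{Introduction}

Geometric invariant theory (GIT) offers a canonical way to compactify a moduli space: embed the varieties by a high power of the polarization and add the Chow semi-stable limits. For curves, Mumford \cite{Mu} showed that the limits are independent of the power. Koll\'ar asked whether they also stabilize in higher dimension, and Wang and Xu \cite{WX} showed that they do not for surfaces of general type. Polarized K3 surfaces are asymptotically Chow stable, by Donaldson \cite{Do} in the smooth case and by Li \cite{Li} in the presence of ADE singularities. We settle the stabilization question for K3 surfaces, and the answer is positive.

A \emph{degenerate K3 surface} is a connected projective semi log canonical (slc) surface $X$ with $\omega_X\cong\OO_X$ and $H^1(\OO_X)=0$. Smooth surfaces are allowed. A polarization is an ample invertible sheaf $L$, and its degree is $d=L^2$. We work over $\mathbb C$.

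\begin{theorem}\label{thm:main}
For every $d$ there is an integer $k_0$ with the following properties. Consider a family of smooth polarized K3 surfaces of degree $d$ over a punctured curve.
\begin{enumerate}
\item After a finite base change it extends to a flat polarized family whose central fibre $(X,L)$ is a degenerate K3 surface such that $(X,L^k)$ is Chow semi-stable for all $k\ge k_0$.
\item Conversely, embed the family by $L^k$ for one $k\ge k_0$. Then every flat limit with semi-stable Chow point is as in (1).
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:quotient}
Let $Z_k$ be the closure in the Chow variety of the locus of smooth primitively polarized K3 surfaces of degree $d$, embedded by $L^k$. For $k\ge k_0$, all points of $Z_k^{ss}$ are degenerate K3 surfaces, and the normalization of the projective quotient $Z_k^{ss}/\!/\mathrm{SL}$ is independent of $k$.
\end{corollary}

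Our starting point is the relative criterion of Gulbrandsen, Halle and Hulek \cite{GHH}, which was devised for degenerations of Hilbert schemes of K3 surfaces. Its principle is that one parameter subgroups ($1$-PS) without a limit may be ignored. The locus of degenerate K3 surfaces lies outside their setting, but it obeys the same principle, even for semi-stability in the whole Chow variety.

\begin{theorem}\label{thm:criterion}
Let $(X,L)$ be a polarized degenerate K3 surface of degree $d$, and let $k\ge k_0$. Then $(X,L^k)$ is Chow semi-stable if and only if the Chow weight is nonnegative for every test configuration whose central fibre is a degenerate K3 surface and on which $L$ extends to an ample invertible sheaf. This condition is independent of $k$.
\end{theorem}

A family of K3 surfaces usually has infinitely many slc limits with trivial dualizing sheaf, and the index of the polarization on them is unbounded. We first prove that the Chow height decreases when such a limit is rounded to one of index one. We then show that all other degenerations may be ignored. For this we deform an arbitrary filtration to an slc one. Clifford's theorem bounds the cost of the deformation by a multiple of the time during which it is far from finished, and this time tends to zero as $k\to\infty$.

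The characterization of semi-stable limits by heights is taken from \cite{WX}; see Goto \cite{Go} for a non-archimedean version and for abelian varieties. The use of Clifford's theorem goes back to \cite{Mu}. The rounding theorem was suggested by the saturation theorem of Knutson and Tao \cite{KT}. Its proof relies on \cite{ABB,KX}, and is related to the work of Blum and Liu \cite{BL}. The variance estimate in Lemma \ref{lem:growth} follows an idea from optimal transport \cite{DM}. Alexeev and Engel \cite{AE} construct modular compactifications for K3 surfaces using an auxiliary divisor. We do not compare these with ours, nor do we make $k_0$ explicit.

Section \ref{sec:heights} contains the rounding theorem. In Section \ref{sec:statement} we state the precise form of the criterion and deduce the results above. Section \ref{sec:geometric} constructs the deformation, and Section \ref{sec:proof} proves the criterion. We end with two examples.

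\subsection{Notation and preliminaries}

Let $(X,L)$ be a polarized degenerate K3 surface and $R_m=H^0(X,L^m)$. We use the following facts \cite{Fu1,Fu2,Ko}.

For $m>0$ the higher cohomology of $L^m$ vanishes, $\dim R_m=m^2d/2+2$, and restriction of $R_m$ to any log canonical (lc) centre is surjective. In particular no lc centre lies in the base locus of $L$. There is an $r_0$ such that $L^m$ is always very ample for $m\ge r_0$. So the pairs $(X,L)$ of degree $d$ form a bounded family, and constants attached to $X$ can be chosen to depend only on $d$. The linearly normal degenerate K3 surfaces form an open subset $\mathcal H$ of the Hilbert scheme.

By a \emph{component} $V$ of $X$ we mean a component of its normalization. On the minimal resolution of $V$, a generator $\Omega$ of $\omega_X$ has no zeros and has simple poles along a nodal curve $D$. A \emph{crepant model} is obtained from it by blowing up nodes. The \emph{lc valuations} are the monomial valuations along $D$. They form a cone complex whose apex is the trivial valuation $0_V$.

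Moving parts of linear systems are regarded as nef divisors on a sufficiently high resolution. A curve is \emph{null} for a nef divisor $M$ if its $M$-degree is zero. A \emph{filtration} of a vector space is written as a function $G$ with values in $\QQ\cup\{\infty\}$ such that the sets $\{G\ge\tau\}$ are subspaces. Any two filtrations have a common adapted basis. The \emph{weights} of $G$ are its values on such a basis.

\section{Minimal models and their heights}\label{sec:heights}

Let $\OO$ be the local ring of a point on a smooth curve, with uniformizer $t$ and fraction field $K$. Let $(X_K,L)$ be a polarized degenerate K3 surface over $K$. We allow finite base changes throughout, normalizing valuations and lengths by $t$.

\begin{definition}
A \emph{minimal model} is a flat projective extension $\XX$ of $X_K$ whose central fibre is a degenerate K3 surface, with an ample $\QQ$-line bundle $\LL$ extending $L$. It is \emph{integral} if $\LL$ is invertible. A \emph{minimal test configuration} is a $\Gm$-equivariant minimal model of a constant family.
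\end{definition}

After base change $\LL$ is given by a Weil divisor, and we put $\Lambda_m=H^0(\XX,m\LL)$. For two minimal models and divisible $m$, the relative length of $\Lambda_m$ over $\Lambda'_m$ is a polynomial. It is odd by Serre duality, say $am^3+cm$. We define the \emph{height}, up to an additive constant, by
\begin{equation}\label{eq:height}
\hgt(\XX)-\hgt(\XX')=4a/d-c .
\end{equation}
The trivial test configuration is given height zero. If $m\LL$ is very ample, the Chow height \cite[\S2]{WX} of the embedded model is
\[
(m^2d/2+2)\cdot 2am/d-(am^3+cm)=m\hgt(\XX),
\]
where $\XX'$ is taken as origin. For a test configuration this is the Chow weight, with the sign for which semi-stability means nonnegativity.

\begin{lemma}\label{lem:compare}
Let $\XX,\XX'$ be minimal models, with $\XX'$ integral and with central fibre $X'$. For $\sigma\in R_m(X')$ let $G(\sigma)$ be the largest $j$ such that $\sigma$ lifts to $\Lambda'_m\cap t^j\Lambda_m$. Then $G$ defines a minimal test configuration of $X'$. Moreover $G(\sigma^n)=nG(\sigma)$, and the same holds for the quotient filtration on each lc centre of $X'$.
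\end{lemma}

\begin{proof}
The projective cones of $\bigoplus\Lambda_m$ and $\bigoplus\Lambda'_m$, with their divisors at infinity, are families of slc Calabi--Yau pairs with ample boundary. The stack of such pairs is S-complete \cite{ABB}: the two families extend to an equivariant family of such pairs over $\operatorname{Spec}\OO[x,y]/(xy-t)$. The complement of the divisor at infinity is affine, and its functions extend across codimension two. Its restriction to one axis is therefore the spectrum of the Rees algebra of $G$. The central fibre is reduced, which gives $G(\sigma^n)=nG(\sigma)$. The same argument applies to the cone over an lc centre, as intersections of unions of lc centres are reduced \cite[\S7.1]{Ko}. Adjunction to the divisor at infinity gives minimality.
\end{proof}

\begin{lemma}\label{lem:surface}
Let $V$ be a component of a polarized degenerate K3 surface, with minimal resolution $(Y,D)$. On $S_m=H^0(Y,mL)$ let
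\[
G(\sigma)=\min_j\,(v_j(\sigma)+mc_j)
\]
for finitely many rational lc valuations $v_j$ and rational $c_j\ge0$. Assume $G=0$ on $S_1\setminus0$. Put $I_m=H^0(Y,mL-D)$, write $w$ for the sum of the weights, and let $a=\lim w(S_m)/m^3$. Then $w(S_m)+w(I_m)\le 2am^3$ for divisible $m$.
\end{lemma}

\begin{proof}
Every nontrivial lc valuation is positive on $I_1$. So if $I_1\ne0$, some $v_j$ is trivial with $c_j=0$, and $G=0$. Assume $I_1=H^0(K_Y+L)=0$. By Riemann--Roch, $K_Y+L$ is not nef. By the classification of extremal rays, either $Y=\PP^2$ and $L$ has degree $1$ or $2$, or $Y$ is a $\PP^1$-bundle over a curve of genus at most one and $L$ has degree one on the fibres.

Suppose the genus is one. If $D$ consists of two sections, then $S_m=\bigoplus_j H^0(A^{m-j}B^j)$ for two line bundles $A,B$ on the base, both with sections. The $j$-th summand has weight $mg(j/m)$, where $g$ is piecewise linear and $g(0)=g(1)=0$. For $0<j<m$ it has dimension $m\ell(j/m)$ with $\ell$ linear. The trapezoid rule is exact for $\ell g$, since its error is proportional to $\ell'\int g'=0$. This gives equality. Otherwise $D$ is an irreducible bisection. The graded pieces for $\ord_D$ then have dimension $mL^2$ for $j<m/2$ and half of this for $j=m/2$, and equality follows in the same way.

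Now let $Y$ be rational. If $D$ is smooth, replace it by the toric boundary of $Y$, and $\ord_D$ by the least order along its components. This does not change the weights. So we may assume that $D$ has a node. If the ample model is a cone whose exceptional curve lies in $D$, call this curve $E$. Otherwise blow up a node $x$ of $D$ and let $E$ be the exceptional curve. Let $\nu$ be the rank two valuation given by $E$ and a node $y\in E$ of the boundary.

We claim that the Okounkov body $\Delta$ of $\nu$ is a lattice polygon, that $\nu(S_1)=\Delta\cap\mathbb Z^2$, and that $\nu(I_m)$ lies in the interior of $m\Delta$. Choose a toric structure for which $x$ is a fixed point. The claim is clear if the flag is toric, as it can be made in the cone case. Otherwise place the corner of the moment polygon belonging to $x$ at the origin. The polygon is a standard triangle, or has vertices $(0,0),(p,0),(q,1),(0,1)$ with $p\ge1$. Let $\ell(n)$ be the lattice length of its slice $z_1+z_2=n$. Then $\Delta=\{(n,z):0\le z\le\ell(n)\}$, which is a lattice polygon. The other two assertions follow by counting monomials, because every integral slice of a dilated moment polygon has an integral end point.

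For $z\in\Delta\cap\QQ^2$ put $g(z)=\sup\{G(\sigma)/m:\sigma\in S_m,\ \nu(\sigma)=mz\}$. This function is concave and nonnegative, and $a=\int_\Delta g$ by \cite{BC}. We show that it vanishes at lattice points. Otherwise there are $\theta\in S_1$ and $\sigma\in S_m$ with $\nu(\sigma)=m\nu(\theta)$ and $G(\sigma)>0$. Reduce everything modulo a large prime $p$, and view sections as rational functions. Let $\psi(f)=\mathcal C(f\Omega)/\Omega$, where $\mathcal C$ is the Cartier operator. Then $\ord\psi(f)\ge\lfloor\ord(f)/p\rfloor$ along every curve of $Y$, and $v(\psi f)\ge v(f)/p$ for lc valuations. For $q=p^e\ge m$ the element $\psi^e(\sigma\theta^{q-m})$ therefore lies in $S_1$ and has $G>0$. It is nonzero, since the leading exponent $q\nu(\theta)$ is divisible by $q$. This is a contradiction.

Finally, triangulate $\Delta$ into unimodular triangles and divide each into $m^2$ equal ones. On each small triangle, the mean of $g$ is at least its mean over the vertices. Summing, interior points of $\Delta\cap\frac1m\mathbb Z^2$ receive weight $m^{-2}$ and boundary points half of this. The only exceptions are lattice points of $\Delta$, where $g=0$. This is the required inequality.
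\end{proof}

\begin{theorem}[Rounding]\label{thm:round}
For every minimal model $\XX$ there are an integral minimal model $\XX'$ and $\gamma\ge0$ such that $\Lambda'_m\subset\Lambda_m\subset t^{-m\gamma}\Lambda'_m$ for all $m$, and
\[
\hgt(\XX)\ge\hgt(\XX')+2\gamma/(3d).
\]
The construction is compatible with group actions.
\end{theorem}

\begin{proof}
A general $\sigma\in\Lambda_1$ satisfies $v(\sigma)=v(\Lambda_1)$ for all lc places $v$ of $(\XX,\XX_0)$, by Bertini's theorem on a log resolution. Its divisor $S\subset X_K$ contains no lc centre. By \cite{KX}, the pair $(X_K,\epsilon S)$ extends to a family of slc pairs $(\XX',\epsilon\mathscr S)$ with trivial canonical class and $\mathscr S$ ample. As in \cite{AET}, $\mathscr S$ is Cartier. Indeed it is Cartier in codimension two and meets only hypersurface singularities, whose local Picard groups in dimension three are torsion free. Put $\LL'=\OO(\mathscr S)$. All minimal models have the same lc places, and $\mathscr S$ contains none of their centres. So $\Lambda'_m$ is defined by the inequalities $v\ge m\,v(\Lambda_1)$. It is independent of $\sigma$, it lies in $\Lambda_m$, and $\Lambda'_1=\Lambda_1$.

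The filtration $G$ of Lemma \ref{lem:compare} is thus nonnegative and vanishes on $R_1(X')\setminus 0$. Its total weight is $am^3+cm$. Let $\gamma=\sup G/m$. A nonnegative concave function on an Okounkov body has mean at least a third of its maximum, so $a\ge\gamma/6$. It remains to prove $c\le0$.

By Lemma \ref{lem:compare}, $G$ induces the zero filtration at every lc point. Let $C$ be a double curve. By adjunction, the induced filtration on $C$ is defined by the trivial valuation and the orders at the points of $C^\nu$ over lc points. There are at most two such points. If there are fewer than two, some nonzero section in $H^0(C,L)$ vanishes at them, so the filtration is zero. This covers all curves with pinch points.

Let $V$ be a component with conductor $D_V$, and let $G_V$ be the filtration given by the normalized test configuration. Suppose $\sigma\in H^0(V,L)$ has $G_V(\sigma)>0$. It vanishes over the lc points. Its restriction to a component of $D_V$ vanishes if the filtration on the double curve is zero. Otherwise it descends to the double curve with positive weight, and again vanishes. So $\sigma$ extends by zero to $X'$, and $\sigma=0$. Thus Lemma \ref{lem:surface} applies to $G_V$.

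Let $N$ be the double locus. The conductor sequence gives an identity
\[
am^3+cm=w_N+\sum_V(w_V-w_{D_V})
\]
of weight polynomials. By Riemann--Roch and adjunction, the linear coefficients of $w_N$ and $w_{D_V}$ are combinations of the weights at lc points and pinch points, so they vanish. Hence $c=\sum c_V$, where $c_V$ is the linear coefficient of $w_V$. The normalized test configurations are crepant, so $2w_V-w_{D_V}$ has no quadratic term. This polynomial is $w(S_m)+w(I_m)$, and Lemma \ref{lem:surface} gives $c_V\le0$.
\end{proof}

\begin{proposition}\label{prop:optimal}
If $X_K$ is smooth, there is a minimal model of least height. Every such model is integral, and every minimal test configuration of its central fibre has nonnegative height.
\end{proposition}

\begin{proof}
Minimal models exist by \cite{KX}. Choose $m\ge r_0$ such that $(X_K,L^m)$ is Chow stable \cite{Do}, and an invariant $f$ which is nonzero at its Chow point. By Theorem \ref{thm:round} it suffices to minimize among models embedded by $m\LL$. These are sections of the closure $Z$ of the orbit of $X_K$ in $\mathcal H\times\operatorname{Spec}\OO$. Up to normalization, the height of a section is the order of vanishing of $f$ along it. After base change, the normalization of $Z$ has reduced central fibre. Choose the component on which $f$ has least order. A general section through a general point of it has least height. Integrality follows from Theorem \ref{thm:round}.

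Represent a minimal test configuration of the central fibre by a $1$-PS $\lambda$ in a high embedding. For small rational $\epsilon>0$, the model $\lambda(t^\epsilon)\XX$ has the same central fibre as the test configuration. So it is minimal, and its height is $\hgt(\XX)+\epsilon\hgt(\lambda)$.
\end{proof}

\section{The numerical criterion --- statement}\label{sec:statement}

Let $(X,L)$ be a polarized degenerate K3 surface with an action of a torus $\TT$ containing the scalars. We call $(X,L,\TT)$ \emph{strict} if every $\TT$-equivariant minimal test configuration has nonnegative height, with equality only for the products defined by rational $1$-PSs of $\TT$.

An invariant filtration can be \emph{twisted} by adding the weights of such a $1$-PS. In the strict case this does not change its Chow weight. For an invariant filtration $G$ of $R_k$, let $\|G\|$ be the least difference between the largest and the smallest weight among all twists. Put $Q=k^2d$ and $N=Q/2+2$. The Chow weight of $G$ is
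\[
h(G)=\frac{2N}{Q}\,e(G)-w(G),
\]
where $w(G)$ is the sum of the weights and $e(G)$ is the leading coefficient of the weight polynomial of the filtration generated by $G$.

\begin{theorem}\label{thm:strict}
There is $k_0=k_0(d)\ge r_0$ such that, if $(X,L,\TT)$ is strict and $k\ge k_0$, then $h(G)>0$ for every invariant filtration $G$ of $R_k$ with $\|G\|>0$.
\end{theorem}

By Kempf's theorem \cite{Ke}, the Chow point of $(X,L^k)$ is then polystable. We first treat minimal test configurations.

\begin{lemma}\label{lem:coercive}
There is $c=c(d)>0$ such that, if $(X,L,\TT)$ is strict and $G$ is the filtration of $R_k$ given by an equivariant minimal test configuration with $k\LL$ invertible, then $h(G)\ge c\|G\|$, provided $k\LL$ is globally generated.
\end{lemma}

\begin{proof}
We have $h(G)=k\hgt$. Extend the norm to test configurations by using the asymptotic range of weights divided by the exponent. By Theorem \ref{thm:round}, it suffices to bound the height of an integral configuration from below by its norm. Such a configuration is given by a $1$-PS in the embedding by $L^{r_0}$, lying in a maximal torus which contains the image of $\TT$. Consider the cone containing it in the normal fan of the state polytope of the Hilbert point of $X$. Only finitely many cones occur for given $d$. The limit of $X$ under any element of the closed cone specializes to the given central fibre, so it lies in $\mathcal H$. The height is linear on the cone. On each of a fixed finite set of integral generators it has bounded denominator, and it is positive unless the generator belongs to $\TT$. This gives the bound.
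\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
The Chow weight of an integral minimal test configuration is $k$ times its height, so the condition is necessary and independent of $k$. Assume it holds. By Theorem \ref{thm:round}, all minimal test configurations have nonnegative height, and those of height zero are integral.

Start with $\TT$ the scalars. If $(X,L,\TT)$ is not strict, replace $X$ by the central fibre of an equivariant configuration $\lambda$ of height zero not coming from $\TT$, and enlarge $\TT$ by $\lambda$. An equivariant minimal test configuration $\lambda'$ of the new surface gives one of the old surface with the same height, namely $n\lambda+\lambda'$ for $n\gg0$. So nonnegativity persists for equivariant configurations. The rank of the torus acting on $R_{r_0}$ increases, so we reach a strict surface $X_\infty$. It is polystable for $k\ge k_0$, hence $X$ is semi-stable.
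\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:quotient}]
Part (1) follows from Proposition \ref{prop:optimal} and Theorem \ref{thm:criterion}. Let $Y$ be another semi-stable limit for some $k\ge k_0$. The quotient is separated, so the orbit closure of its Chow point contains that of $X_\infty$. Hence $Y$ specializes to a subscheme with the cycle and Hilbert polynomial of $X_\infty$, which must be $X_\infty$. Thus $Y\in\mathcal H$ and the model is minimal. It has least height by \cite[\S2.3]{WX}, and (2) follows from Proposition \ref{prop:optimal}.

For $k,k'\ge k_0$ the two quotients are birational, and any family has limits in both represented by the same $(X_\infty,L)$. Since $L^k$ determines $L$ up to finitely many choices, the graph of the birational map is finite over both quotients.
\end{proof}

\section{Geometric estimates}\label{sec:geometric}

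\subsection{Filtrations and valuations}
Let $k$ be large and let $G$ be a filtration of $R_k$. For a valuation $v$ on a component $V$, put
\[
\varphi(v)=\max_\sigma\,(G(\sigma)-v(\sigma)).
\]
Sections attaining the maximum are \emph{dominant} at $v$. Extend $v$ to $V\times\mathbb A^1$ by $v(t)=1$. The residues of the elements $t^{-G(\sigma)}\sigma$, for dominant $\sigma$, span a linear system graded by the weights $G(\sigma)$. We call $v$ \emph{mobile} if this space has dimension at least two. For a divisorial or trivial $v$ it is a linear system on a surface, with moving part $M_v$.

The integral closure of the Rees algebra of $G$ in $\bigoplus R_{km}[t^{\pm1}]$ defines a test configuration with a globally generated polarization $\MM$. After base change its central fibre is reduced. The components of this fibre are the $v$ with $M_v^2>0$. If all of them are lc valuations, the test configuration is minimal, by adjunction.

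We call $G$ \emph{saturated} if $G(\sigma)=\min_v(v(\sigma)+\varphi(v))$. Saturation preserves $\varphi$ and $e(G)$, and strictly decreases $h$ if it changes $G$. Write $e=\sum e_V$ and $Q=\sum Q_V$ for the contributions of the components. If $\varphi'$ belongs to another test configuration, then \cite[\S7]{BHJ}
\begin{equation}\label{eq:concave}
e_V(\varphi')-e_V(\varphi)\le\tfrac12\sum_{v\text{ on }V}M_v^2\,(\varphi'-\varphi)(v).
\end{equation}

Take semi-stable log resolutions of the components of the test configuration. An lc valuation is mobile precisely when $\MM$ is nontrivial on its centre. So the mobile lc valuations form a finite graph. We glue the unbounded edges corresponding to the same curve over the double locus of $X$. A \emph{piece} $\Pi$ is a connected component of the resulting graph, or a single immobile $0_V$. Put
\[
P=\sum_{v\in\Pi}M_v^2,\qquad G^\Pi(\sigma)=\min_{v\in\Pi}\,(v(\sigma)+\varphi(v)).
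\]
The minimum is attained at a vertex, because $v(\sigma)$ is concave and $\varphi$ is linear on each edge. The \emph{rank} $r$ of $\Pi$ is the number of elements with $G=G^\Pi$ in a common adapted basis. It is the dimension of the linear system induced on the union of the surfaces in $\Pi$.

\begin{lemma}\label{lem:clifford}
If $P>0$, then $r\le P/2+2$. If $P=0$ and $0_V\in\Pi$, then $r\le\mu+1$, where $\mu$ is the number of components of a general member of $M_{0_V}$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a general member of the system generating $\MM$. Its divisors on the resolutions glue to a family of nodal curves. The relative dualizing sheaf of this family is the restriction of $\MM(\sum a_vY_v)$. Here the $Y_v$ are the vertical components and $a_v\ge0$ is the order of $\Omega$, which vanishes exactly when $v$ is lc.

Let $C$ be the part of the central curve lying on the surfaces in $\Pi$. Every component meeting $C$ from outside has $a_v\ge1$. Hence $\omega_C=\MM|_C(B)$, with $B$ effective and supported at smooth points. Choose a divisor $A$ of $\MM|_C$ disjoint from $B$ and the nodes. On a connected component of genus $g$, the spaces $H^0(A)$ and $H^0(B)$ meet only in the constants inside $H^0(A+B)$. So $h^0(A)+h^0(B)\le g+1$, and Riemann--Roch gives $h^0(A)\le\deg A/2+1$.

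A section vanishing on $C$ is a multiple of $\sigma$ on each surface of $\Pi$, and the factors agree by connectedness. Thus $r\le1+P/2+h^0(\OO_C)$. On each surface, $C$ is irreducible or a union of fibres of a pencil. Consequently every connected component of $C$ meets every surface of $\Pi$, and both statements follow.
\end{proof}

\begin{proposition}\label{prop:flow}
Let $G$ be saturated and fix a component $V_0$. There are $T\ge0$ and a saturated filtration $G^\sharp$, with $G\le G^\sharp\le G+T$, which defines a minimal test configuration and has the following properties. Put
\[
G_s=\min(G+s,G^\sharp),
\]
and let $\Pi(s)$ be the piece of $G_s$ containing $0_{V_0}$, with invariants $P(s)$ and $r(s)$.
\begin{enumerate}
\item The pieces $\Pi(s)$ increase with $s$, and $\varphi_s=\varphi^\sharp$ on $\Pi(s)$.
\item The function $w(G_s)$ has derivative $N-r(s)$.
\item $P(s)<Q$ for $s<T$.
\end{enumerate}
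If $G$ is $\TT$-invariant, so is $G^\sharp$.
\end{proposition}

\begin{proof}
Given $G_s$ with piece $\Pi$, put $G_{s+x}=\min(G_s+x,G^\Pi)$. Let $x$ increase to the smallest positive difference $G^\Pi-G_s$ on a common adapted basis. Before this moment the rising basis elements are dominant nowhere on $\Pi$, so the piece is unchanged. At this moment the new piece contains $\Pi$ and has larger rank, and we repeat the construction.

After finitely many steps all differences are zero or infinite. Then $r$ is the dimension of the restriction of $R_k$ to the union $X_1$ of the components met by $\Pi$. As $\mu=O(k)$, Lemma \ref{lem:clifford} gives $P>0$. If $X_1\ne X$, Riemann--Roch shows that $r$ exceeds $k^2(L^2\cdot X_1)/2$ by a quantity of order $k$, contradicting that lemma. So $r=N$, and the lemma gives $P=Q$. Hence all components of the final test configuration are lc. The functions $G^\Pi$ decrease during the construction, which gives the formula for $G_s$. Finally, lc valuations are $\TT$-invariant.
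\end{proof}

We call the normalized components of the central fibre of $G^\sharp$ the \emph{cells}. The $i$-th cell corresponds to a valuation $v_i$ and carries a polarization $L_i$ of degree $d_i$. Its \emph{edges} are the components of its conductor. On its minimal resolution $K+3L_i$ is nef, so its edges have total degree at most $3d_i$.

\subsection{Curves of small degree}
From now on $c,C$ denote positive constants independent of $k$ and $G$. We shall often use the following consequence of the Hodge index theorem. Let $M$ and $M-\Delta$ be nef, with $M$ big and $\Delta$ effective, and put $y=M^2-(M-\Delta)^2$. Then $M\cdot\Delta\le y$ and $-\Delta^2\le y$. Projecting to $M^\perp$ gives
\begin{equation}\label{eq:hodge}
F\cdot\Delta\le 3\,(F\cdot M)\sqrt{y/M^2}\qquad\text{for every nef }F.
\end{equation}

\begin{lemma}\label{lem:ruling}
Let $Y$ be a smooth surface with a reduced nodal anticanonical divisor $D\neq0$, and let $M$ be a nef and big $\QQ$-divisor with $M^2\le Q$. Assume $M\cdot E\ge k$ for every nonzero nef integral class $E$ orthogonal to the components of $D$ and to the null curves of $M$. Then there is a class $F$ with $M\cdot F\le C\sqrt{M^2}$ which is the fibre of a ruling, or the pullback of a line under a birational morphism to $\PP^2$. It is orthogonal to every connected union of null curves which meets $D$ and has no component in $D$.
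\end{lemma}

\begin{proof}
Run the minimal model program with scaling for $M+xK_Y$, and let $M_x$ be the resulting nef divisors. It ends at some $x_1$ with a ruled surface or $\PP^2$, and gives a class $F$ with $M\cdot F\le3x_1$. The null curves in the statement are contracted at $x=0$. So it suffices to show $x_1\le C\sqrt{M^2}$.

The function $M_x^2$ has values in $[0,M^2]$, and its second derivative is twice the integer $K^2$ of the current model. Hence $K^2\ne0$ only on a set of length at most $2\sqrt{M^2}$. Suppose $K^2=0$ on an interval $[x,x+B\sqrt{M^2}]$ with $B$ large. Let $E\sim-K$ be the image of $D$ on the model of this interval, and put $b=M_x\cdot E=M\cdot E>0$. Then $M_x^2\ge2bB\sqrt{M^2}$, so $b<k$ and $M_x^2>4b^2$.

Let $A$ be the image of a component of $D$ or of a null curve. Then $M_x\cdot A\le b$. If $E\cdot A>0$, adjunction gives $A^2\ge-1$, so $(E+A)^2\ge1$ and $M_x^2\le4b^2$, which is false. As $E^2=0$, it follows that $E$ is nef and orthogonal to all these curves. The hypothesis gives $b\ge k$, a contradiction.
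\end{proof}

\begin{lemma}\label{lem:divisible}
\begin{enumerate}
\item The minimal resolution of a cell, with $M=L_i$, satisfies the assumption on $M\cdot E$ in Lemma \ref{lem:ruling}.
\item Let $F\neq0$ be an effective $1$-cycle on the cells, which avoids their singular points and meets their edges at general points. If it has the same degree on the two sides of each double curve, then $\MM\cdot F\ge k/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the normalized total space, $\MM$ is $k$ times a Weil divisor $\Lambda$ extending $L$, plus a vertical divisor. In (1), the class $E$ comes from the homology of the complement of $D$ and the exceptional curves. There $\Lambda$ is Cartier and vertical divisors are principal, so $k$ divides $L_i\cdot E$.

In (2), the total space along a double curve has the form $xy=t^m$, or its normalization is smooth. So $F$ is orthogonal to all vertical divisors. The fractional contributions to $\Lambda\cdot F$ from the two sides of a double curve cancel, except that they may be half-integers when the sides are interchanged by monodromy. Hence $\MM\cdot F\in\frac k2\mathbb Z$.
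\end{proof}

Each cell therefore carries a class $F_i$ as in Lemma \ref{lem:ruling}, with $L_i\cdot F_i\le C\sqrt{d_i}$. The only exception is the case where $X$ is a K3 surface with ADE singularities. Then $X$ is the only cell, and we take $F_i=L$.

\section{The numerical criterion --- proof}\label{sec:proof}

Suppose Theorem \ref{thm:strict} fails for a sequence $k\to\infty$. We may assume that $G$ is saturated, $h(G)\le0$, and $\|G\|>0$. Twist $G$ so that its weights lie in $[0,\|G\|]$, apply Proposition \ref{prop:flow}, and rescale so that
\[
\|G\|+T=1 .
\]
All weights now lie in $[0,1]$. Write $P=\sum P_V$. By \eqref{eq:concave},
\[
d\kappa_V=\tfrac12(Q_V-P_V(s))\,ds-de_V(G_s)
\]
is a nonnegative measure. Let $\kappa$ be the total mass of $\sum\kappa_V$. By Proposition \ref{prop:flow}(2),
\begin{equation}\label{eq:basic}
h(G)=h(G^\sharp)+\frac{2N}Q\,\kappa+\int_0^T\Bigl(\frac P2+\frac{2P}Q-r\Bigr)ds .
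\end{equation}
Once $P>0$, the integrand is at least $-2(1-P/Q)$ by Lemma \ref{lem:clifford}. Our main task is to show that $\int(1-P/Q)\to0$ if $\kappa$ stays bounded.

\subsection{Linear systems on the cells}
The basis elements with $G^\sharp-G\le s$ span a linear system $W_s$ on the central fibre of $G^\sharp$. Let $M_i(s)$ be its moving part on the $i$-th cell. This equals $M_{v_i}$ for $G_s$ if $v_i\in\Pi(s)$.

The cell is \emph{born} once $W_s$ is nonzero on it, \emph{full} once $M_i=L_i$, and \emph{active} in between, say for a time $\ell_i$. For a born cell put $y_i=d_i-M_i^2$, and let $b_i$ be the sum of $M_i\cdot E$ over the prime divisors $E$ in the base divisor $L_i-M_i$. Let $y=\sum y_i$, over the born cells.

Let $u_i(s)$ be the limit of $m^{-2}$ times the self-intersection of the moving part, on the $i$-th cell, of the span of the products $W_{s_1}\cdots W_{s_m}$ with $\sum s_j\le ms$. After birth $\sqrt{u_i}$ is concave, and
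\begin{equation}\label{eq:mix}
u_i((1-x)a+xb)\ge((1-x)M_i(a)+xM_i(b))^2,\qquad 0\le x\le 1 .
\end{equation}

\begin{lemma}\label{lem:defect}
We have $2\kappa\ge\int(\sum u_i-P)$, and $\int(u_i-M_i^2)$ is at least $\ell_i/3$ and at least $\frac12\int b_i$. Moreover $\kappa\ge T/6$.
\end{lemma}

\begin{proof}
Write the Chow form in a basis adapted to $G$ and $G^\sharp$. Keeping only the monomials which survive in the limit under $G^\sharp$ gives a lower bound for $e(G)$. By Mumford's formula for the weight of the limit cycle, this bound is $e(G^\sharp)-\frac12\int(Q-\sum u_i)$. This is the first inequality.

Apply \eqref{eq:mix} between consecutive jumps of the integer $M_i^2$. This gives $u_i-M_i^2\ge x^2$, hence the bound $\ell_i/3$.

Let $[a,b)$ be a maximal interval on which a prime divisor $E$ has constant positive coefficient in $L_i-M_i$. At time $s\in[a,b)$, the combination in \eqref{eq:mix} lowers this coefficient by at least $x_E=(s-a)/(b-a)$. The sum of these linear systems for the various $E$, together with $M_i(s)$, has a nef moving part $M'\ge M_i(s)$. Thus
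\[
u_i-M_i^2\ge M_i\cdot(M'-M_i)\ge\sum_E x_E\,M_i\cdot E .
\]
Both $x_E$ and $M_i\cdot E$ are nondecreasing on $[a,b)$, so integration gives the bound $\frac12\int b_i$.

If no cell is active at a time $s<T$, then all are full by connectedness, and $\sum M_i^2-P\ge1$. Hence $2\kappa\ge T/3$.
\end{proof}

Until \S\ref{ss:end} we assume that $\kappa$ is bounded. Let $f(s)$ be the sum of $\sum u_i-P$, of $\sum b_i$, and of the number of active cells. Then $\int f\le C\kappa$. Fix a large constant $B$. Call $s$ \emph{regular} if $f(s)\le B$ and every interval $[s,s+\delta]$ has mass at most $B\delta$ for $f\,ds+\sum d\kappa_V$. By the maximal inequality, the irregular times have measure $O(1/B)$. Constants written $c,C$ may now depend on $B$, but those in $O(1/B)$ do not.

\begin{lemma}\label{lem:fill}
The regular times with $y(s)>k^{1/4}$ have measure $O(1/B)+o(1)$.
\end{lemma}

\begin{proof}
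We first discard a part of each active period. Discard its initial segment of length $\ell_i/B$. After that $u_i\ge d_i/B^2$. On the part where $u_i\le d_i-1$, the monotone function $\log(\sqrt{u_i})'$ has variation $O(\log k)$. Discard the times $s$ at which it drops by more than $Bx\log k/\ell_i$ on some $[s,s+x]$. These have measure $O(\ell_i/B)$.

At a remaining regular time with $y_i\ge2B$, concavity gives $u_i'\ge y_i/(2B\ell_i)$. Put
\[
\delta_i=\frac{\sqrt{y_i}}{u_i'\log^2k}\le\frac{2B\ell_i}{\sqrt{y_i}\log^2k}.
\]
Discard $s$ also if $F_i\cdot M_i$ jumps in $(s,s+\delta_i]$. By \eqref{eq:hodge}, at most $C\sqrt{y_i}$ jumps remain after time $s$. Summing over dyadic ranges of $y_i$, this removes measure at most $C\ell_i/\log k$. Since $\sum\ell_i\le6\kappa$, we have removed measure $O(1/B)+o(1)$ in all.

Suppose a remaining regular $s$ has $y(s)>k^{1/4}$. At most $B$ cells are active. So we can choose $\theta\in[k^c,k^{1/5}]$ such that each born cell is either \emph{large}, $y_i\ge\theta$, or \emph{small}, $y_i\le\theta^{1/100}$. Let $\delta=\delta_{i_0}$ be the least $\delta_i$ among the large cells. Consider the times $s'\in[s,s+\delta]$ with $f(s')\le2B$, which make up at least half of this interval. On the interval, $u_{i_0}$ has slope comparable to $u'_{i_0}(s)$. Hence
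\begin{equation}\label{eq:many}
M_{i_0}(s')^2\text{ takes at least }c\sqrt\theta/\log^2k\text{ values.}
\end{equation}
We contradict this by counting the possible values.

For a large cell put $\Delta_i=M_i(s')-M_i(s)$. By the first two exclusions, the value of $u_i$ at the midpoint of $[s,s']$ exceeds the mean of its end values by at most $Cu_i'\delta^2\log k/\ell_i=o(1)$. So \eqref{eq:mix} with $x=1/2$ gives $-\Delta_i^2\le C$. Moreover $F_i\cdot\Delta_i=0$. If $F_i$ is a ruling, then
\[
\Delta_i=\Phi_i+\sum_p\epsilon_pE_p,\qquad\sum\epsilon_p^2\le C .
\]
Here $\Phi_i$ is an effective sum of $n_i$ fibres, increasing with $s'$. The $E_p$ are the total transforms of the exceptional curves over a relatively minimal model, and the $\epsilon_p$ are integers. If $F_i$ is not a ruling, the same holds with $n_i=0$, up to a bounded divisor supported on $(-2)$-curves in the ADE case.

We claim that $n_{i_0}$ takes at most $C\theta^{1/100}$ values. On a horizontal curve $E$ we have $\Delta_i\cdot E=(n_i+O(1))F_i\cdot E$. On all other edges $\Delta_i$ has bounded degree. If an edge is not in the base locus, the moving parts have the same degree on its two sides. Consider the large ruled cells which can be reached from $i_0$ across such edges, horizontal on both sides. Their numbers $n_i$ determine each other up to bounded errors, because $F_i$ has degree $1$ or $2$ on a horizontal edge. There are three cases.

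(a) One of these cells has a horizontal curve which lies in the base divisor or is exceptional over the cell. Then $M_i(s')$ has degree at most $2B$ on it, and $n_i$ is bounded.

(b) Case (a) fails, and a horizontal edge leads to a small cell, or to an edge of a large cell which is not horizontal. In the latter situation $n_i$ is bounded. In the former, the degree of the moving part of the small cell $j$ on that edge takes at most $C(y_j+1)$ values. Indeed, distinct nested nef and big divisors have distinct squares. If $M_j(s)$ is not big, then $y_j=d_j$ and the edge has degree at most $3d_j$.

(c) Neither (a) nor (b) holds. If $n_{i_0}$ is sufficiently large, then so are all the $n_i$, and their ratios are close to powers of two. The matching conditions then have an exact solution $\sum a_iF_i$ with bounded positive integers $a_i$. By Lemma \ref{lem:divisible}(2), one of the cells has $M_i\cdot F_i=L_i\cdot F_i\ge ck$, hence $M_i\cdot\Delta_i\ge ck$. But $M_i^2$ grows by at most $Ck/\log^2k$ on the interval. So $n_{i_0}$ is bounded.

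This proves the claim. Now $M_{i_0}(s)\cdot\Delta_{i_0}$ depends only on the coefficients of $\Delta_{i_0}$ along the at most $B$ base divisors $E$ with $M_{i_0}(s)\cdot E>0$. For each such $E$, the nonzero coefficients of the $E_p$ along $E$ form the multiplicity sequence of the valuation $\ord_E$. Its first term is at most $Ck$, by intersection with $M_{i_0}(s)$. By the proximity equalities, any three consecutive distinct terms $m>m'>m''$ satisfy $m\ge m'+m''$. So it has $O(\log k)$ distinct terms. Thus $M_{i_0}(s')^2$ takes at most $\theta^{1/100}(\log k)^C$ values, contradicting \eqref{eq:many}.
\end{proof}

\subsection{How new cells enter}
Fix a component $V$ and write the nontrivial cells over $V$ as $v_i=\lambda_i\ord_{E_i}$. For $\tau<\varphi^\sharp(0_V)$, the sections of $mkL$ on $V$ of weight at least $m\tau$ are cut out by the conditions
\[
\lambda_i\ord_{E_i}\ge m(\tau-\varphi^\sharp(v_i)).
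\]
On a crepant model containing the $E_i$, write the asymptotic moving part of these systems as $M_\tau=kL-Z_\tau$. By Zariski decomposition, $Z_\tau$ consists of components of $D$ and null curves. The weights on the $i$-th cell are distributed with density $2M_\tau\cdot E_i/\lambda_i$ on their range, the total mass being $d_i$.

The lc directions $w$ with $w(Z_\tau)>0$ form a union of open cones of a fixed cone complex. We call its connected components \emph{arcs}. They change only at boundedly many weights. We call these weights, and $\varphi^\sharp(0_V)$, \emph{special}. A \emph{block} is an arc together with an interval between consecutive special weights.

On a sufficiently high crepant model, arcs correspond to the connected components of $Z_\tau$. To see this, note that a null curve outside $D$ is a $(-1)$-curve meeting $D$ once or a $(-2)$-curve disjoint from $D$. A connected negative definite union of these contains at most one $(-1)$-curve. Let $Z^\circ_\tau$ be the component of $Z_\tau$ belonging to a given block. Then $kL-Z_\tau^\circ$ is nef. Also $M_\tau\cdot Z^\circ_\tau>0$, since otherwise $(Z^\circ_\tau)^2=kL\cdot Z^\circ_\tau\ge0$, against the Hodge index theorem.

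Say that $(w,\tau)$ is \emph{covered} at time $s$ if some nonzero multiple of $w$ lies in $\Pi(s)$ and has dominant sections of weights on both sides of $\tau$. A covered pair stays covered.

For general $\tau$, covering is constant along an arc. Indeed, by convexity the function $(\varphi_s(\lambda w)-\tau)/\lambda$ has a unique minimum. It is attained at the unique point of the ray with dominant weights on both sides of $\tau$. This point is mobile, and it varies continuously with $w$ along the arc.

An \emph{event} on $V$ is a time at which the covered part of a block gains an interval, or at which $0_V$ enters the piece. If $P_V(s')-P_V(s)>y(s)$, a cell outside $\Pi(s)$ contributes to $P_V(s')$. So there is an event in $(s,s']$.

\begin{lemma}\label{lem:events}
Let $s$ be regular. There are at most $C\sqrt{P_V(s)+y(s)}+C$ events on $V$ up to time $s$, and at most $C\sqrt{Q_V-P_V(s)}+C$ after time $s$.
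\end{lemma}

\begin{proof}
We first bound the number of intervals in the covered part of a block. Let $\tau$ be an end point which is not special. Choose a divisor $E$ in the arc with $M_\tau\cdot E>0$. The weights near $\tau$ on the covered side belong to a cell on the ray of $\ord_E$, and $\tau$ is an extreme weight of $W_s$ on it.

Suppose this cell is full. Its sections of weight $\tau$ then move, since $M_\tau\cdot E>0$. They remain dominant along the ray until a weight on the other side of $\tau$ becomes dominant, which must happen as $\tau$ is not special. This whole segment lies in $\Pi(s)$, so $\tau$ is not an end point. Hence the cell is active, and there are at most $2B$ possibilities for $\tau$.

It now suffices to treat an interval $[\tau_1,\tau_2]$ in a block which is entirely covered or entirely uncovered at time $s$. Put $M_j=kL-Z^\circ_{\tau_j}$, $\Delta=M_1-M_2$ and $A=M_1^2-M_2^2$. Then $A$ is the mass carried by these weights on the cells of the arc. So $A\le P_V(s)+y(s)$ in the covered case, and $A\le Q_V-P_V(s)$ in the other.

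Let $n$ be the number of events at which a maximal newly covered interval lies in $[\tau_1,\tau_2]$ and has no special end point. This omits boundedly many events. For each divisor $E$ in the arc, the coefficient of $E$ in $Z_\tau$ at such an end point is the order of a dominant section, hence an integer. The coefficient is strictly increasing in $\tau$. So every such $E$ has coefficient at least $n$ in $\Delta$.

Lemma \ref{lem:ruling} applies to $M_1$ and gives a class $F$. If $F$ has positive degree on a divisor of the arc, then $n\le F\cdot\Delta\le C\sqrt A$ by \eqref{eq:hodge}. Otherwise $F\cdot Z^\circ_{\tau_1}=0$, so $M_1\cdot F\ge k$ and $M_1^2\ge ck^2$. Then \eqref{eq:hodge} gives $L\cdot\Delta\le C\sqrt A$. Push $\Delta$ forward to a fixed crepant model containing a divisor from every arc. Its square is still at least $-A$, so its class has norm at most $C\sqrt A$. Being effective, it has coefficients at most $C\sqrt A$. In both cases $n\le C\sqrt A$.
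\end{proof}

\subsection{Growth of the piece}
Put $A_V(s)=\min(P_V(s),Q_V-P_V(s))$.

\begin{lemma}\label{lem:growth}
If $s$ is regular and $0<\delta\le1$, then
\[
g:=P_V(s+\delta)-P_V(s)+2B\ge c\,\delta A_V(s).
\]
\end{lemma}

\begin{proof}
We may assume $g\le A_V(s)/4$. Put $q=Q_V-P_V(s)$. Consider the filtrations of $H^0(V,mkL)$ defined by $\varphi_s$, by $\varphi_{s+\delta}$, and by their mean $\psi$. Regularity and \eqref{eq:concave} give
\[
e_V(\varphi_{s+\delta})-e_V(\varphi_s)\ge\delta(q-g)/2,\qquad e_V(\psi)-e_V(\varphi_s)\le\delta q/4 .
\]
Let $\rho$ be a limit of the joint distributions of the weights $(a,b)$ of the first two filtrations, divided by $m$. We normalize it to have mass $Q_V/2$. We have $0\le b-a\le\delta$. The surfaces in $\Pi(s)$ give mass at least $P_V(s)/2$ to $\{b=a\}$. The first inequality then gives mass at least $(q-2g)/2$ to $\{b-a\ge\delta/2\}$. By Lagrange's identity,
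\[
\Bigl(\int \exp(a)\,d\rho\int \exp(b)\,d\rho\Bigr)^{1/2}-\int \exp\Bigl(\frac{a+b}2\Bigr)d\rho\ \ge\ c\,\delta^2A_V(s).
\]

Let $J$ be the integral of the exponential function against the weight distribution of $\psi$. Apply the Pr\'ekopa--Leindler inequality to the three concave transforms on an Okounkov body of $V$ \cite{BC}. It shows that the first term above is at most $J$. On a basis adapted to the first two filtrations, the third is at least their mean. So its ordered weights dominate those of $(a+b)/2$, and
\[
J-\int \exp\Bigl(\frac{a+b}2\Bigr)d\rho\le C\Bigl(e_V(\psi)-\frac{e_V(\varphi_s)+e_V(\varphi_{s+\delta})}2\Bigr)\le C\delta g .\qedhere
\]
\end{proof}

Let $u(s)$ be the volume of the graded linear series on $V_0$ consisting of the sections of $G$-weight at least $m(\varphi(0_{V_0})-s)$ in degree $m$. Then $u(s)\ge s^2Q_{V_0}$. The weights of $G_s$ on $V_0$ never exceed $\varphi(0_{V_0})$, and $G_s\le G+s$. Therefore
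\begin{equation}\label{eq:start}
2\kappa\ge\int_0^s(u-P_{V_0}) .
\end{equation}

\begin{proposition}\label{prop:fast}
If $\kappa$ is bounded, then $\int_0^T(1-P/Q)\,ds\to0$.
\end{proposition}

\begin{proof}
By \eqref{eq:start}, $P_{V_0}\ge k$ after a time $o(1)$. By Lemma \ref{lem:fill} we may restrict to later regular times with $y\le k^{1/4}$, at a cost of $O(1/B)+o(1)$.

Consider those with $a\le A_V\le2a$, where $a\ge k/10$. By Lemma \ref{lem:growth}, each is followed by an event within time $Ck^{1/4}/a$. By Lemma \ref{lem:events}, at most $C\sqrt a$ events arise as the next one. Summing over dyadic $a$ and over $V$, these times have measure at most $Ck^{-1/4}$.

At a remaining time, every $V$ satisfies $P_V<k/10$ or $Q_V-P_V<k/10$, and $V_0$ is of the second kind. Suppose both kinds occur. Choose a double curve of $X$ joining some $V$ of the second kind to some $V'$ of the first kind. The edges over it have total degree at least $k$. Those whose cell on the side of $V$ is outside $\Pi(s)$ contribute at most $3k/10$. Of the others, those in the base locus contribute at most $y$. For the rest, the cell on the side of $V'$ is born, so they contribute at most $3(k/10+B+y)$. The sum is less than $k$, a contradiction. Hence $P\ge Q-Ck$. Let $k\to\infty$ and then $B\to\infty$.
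\end{proof}

\subsection{End of the proof}\label{ss:end}
We no longer assume that $\kappa$ is bounded. It remains to control the initial interval $[0,s_0)$ on which $P=0$. There $M_{0_{V_0}}(s)$ consists of $\mu(s)\le Ck$ fibres $F$ of a pencil, and $r\le1+\mu$. Fix $\eta>0$. Let $s_*$ be the first time at which $\mu\ge\eta k$, or $s_*=s_0$ if there is none.

Multiplying this system by the complete one gives $u(s+16/k)\ge16\mu(s)$. We also have $u(s)\ge s^2k^2$. So \eqref{eq:start} gives
\begin{equation}\label{eq:phase0}
\int_0^{s_*}r\le\kappa/4+16\eta+4/k .
\end{equation}

Suppose $s_*<s_0$. At time $s_*$, no lc divisor $E$ on which the pencil moves lies in its base locus. Otherwise its sections would be mobile along the ray of $\ord_E$ until a lower weight became dominant. At that point $M_v^2>0$, so $P>0$.

Let $L_0=kL-Z$ be the moving part of $G^\sharp$ at $0_{V_0}$, on a crepant model. As before, $Z$ consists of lc divisors and null curves, and $L_0\ge\mu F$. We claim $L_0\cdot F\ge\min(\mu/2,k)$. If $F^2>0$ on this model, then $L_0\cdot F\ge\mu$. Assume $F^2=0$, so the lc components of $Z$ are vertical. If all of $Z$ is vertical, then $L_0\cdot F=kL\cdot F\ge k$. Otherwise $Z$ contains a horizontal null curve, whose square is at least $-2$. Its coefficient in $L_0-\mu F$ is then at least $\mu/2$. This proves the claim.

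Thus $0_{V_0}$ is a cell, say with index $0$, and $M_0(s_*)\cdot L_0\ge2c_\eta k^2$ for some $c_\eta>0$. Let $s_1\ge s_0$ be the first time at which $y_0\le c_\eta k^2$. Then $M_0(s_*)\cdot M_0(s_1)\ge c_\eta k^2$. By \eqref{eq:mix} and Lemma \ref{lem:defect},
\[
4\kappa\ge c_\eta k^2(s_0-s_*)^2/(s_1-s_*).
\]
Since $r\le Ck$, the inequality of the means gives
\begin{equation}\label{eq:phase1}
\int_{s_*}^{s_0}r\le\kappa/4+C_\eta(s_1-s_*).
\end{equation}
If $s_*=s_0$ we put $s_1=s_*$.

\begin{proof}[Proof of Theorem \ref{thm:strict}]
Combining \eqref{eq:basic}, \eqref{eq:phase0} and \eqref{eq:phase1},
\[
0\ge h(G)\ge h(G^\sharp)+\frac\kappa2-2\int_0^T\Bigl(1-\frac PQ\Bigr)-16\eta-\frac4k-C_\eta(s_1-s_*).
\]
Since $h(G^\sharp)\ge0$, the quantity $\kappa$ is bounded. The integral therefore tends to zero by Proposition \ref{prop:fast}. So does $s_1-s_*$ by Lemma \ref{lem:fill}, because $y>c_\eta k^2$ on $[s_*,s_1)$. On the other hand, Lemmas \ref{lem:coercive} and \ref{lem:defect} give
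\[
h(G^\sharp)+\kappa/2\ge c\max(\|G\|-T,0)+T/12\ge c',
\]
where $c'>0$ depends only on $d$, because $\|G\|+T=1$. Choosing $\eta<c'/16$ gives a contradiction.
\end{proof}

\section{Examples}

\subsection{Quartic surfaces}
Let $(X,L)$ be a polarized degenerate K3 surface with $L$ very ample. The height of an integral minimal test configuration is at least the Chow weight of its filtration on $R_1$. Indeed, passing to the filtration generated by $R_1$ can only decrease the leading coefficient of the weight polynomial. By Theorem \ref{thm:criterion}, Chow semi-stability of $(X,L)$ therefore implies that of $(X,L^k)$ for all $k\ge k_0$. In particular every slc quartic surface which is semi-stable in the classical sense, as classified by Shah \cite{Sh}, is asymptotically Chow semi-stable.

\subsection{Unions of planes}
Let $X$ be the union of coordinate planes defined by a triangulation of the $2$-sphere. It is a degenerate K3 surface preserved by the diagonal torus. The torus acts on its Chow form through the character whose exponents are the valences of the vertices.

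If the valences are not all equal, some product test configuration has negative height, and $(X,L^k)$ is unstable for every $k$. If they are equal, $(X,L)$ is Chow semi-stable by Kempf's theorem, and the previous example applies. Thus $X$ is asymptotically Chow semi-stable exactly for the tetrahedron, the octahedron and the icosahedron, of degrees $4$, $8$ and $20$. A smoothing of any other such union of planes has a different limit in Theorem \ref{thm:main}.

\end{document}
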